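\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}

\title[Rounding and the maximal dimension for $S_N$]{On rounding and the maximal dimension of an irreducible representation of the symmetric group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Aggarwal and Elboim showed that the largest irreducible representation of $S_N$ has dimension
$$d_N=\sqrt{N!}\,e^{-(\mathfrak d+O(1/\log N))\sqrt N}$$
with $\mathfrak d>0$. We give a short proof of their theorem, starting from the hook length formula, by showing that a rounding of the limit shape is asymptotically optimal. The proof also yields an explicit series for $\mathfrak d\approx 0.7003$ and replaces $1/\log N$ by $N^{-1/8}\log N$.
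\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Write $\mathbb Y_N$ for the set of partitions of $N$. Each $\lambda\in\mathbb Y_N$ labels an irreducible representation of the symmetric group $S_N$, whose dimension we denote by $\dim\lambda$. This paper concerns the growth of
\[
d_N:=\max_{\lambda\in\mathbb Y_N}\dim\lambda ,
\]
a problem posed by Bivins--Metropolis--Stein--Wells \cite{BMSW} in 1954.

The squares of the dimensions add up to $N!$, and there are $e^{O(\sqrt N)}$ of them, so $d_N\ge e^{-C\sqrt N}\sqrt{N!}$. Vershik--Kerov \cite{VK} proved an upper bound of the same form, and asked whether $N^{-1/2}\log (d_N/\sqrt{N!})$ converges. The computations of Kerov--Pass \cite{KP} and Vershik--Pavlov \cite{VP} led to opposite guesses. The question was settled by Aggarwal--Elboim \cite[Theorem 1]{AE}, who proved convergence to a negative constant at rate $C/\log N$. Theirs is the only earlier proof that we know of. It defines the constant through a family of local optimization problems, finds flat near-minimizers of these by an induction on scales, and glues the near-minimizers along the limit shape.

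We give a direct proof that needs none of these steps, and that identifies the constant. Set
\begin{equation}\label{eq:ws}
w_1:=\log\pi,\qquad w_n:=\log\frac{n^2}{n^2-1}\quad(n\ge2),\qquad
\sigma_n:=\frac{4n^2}{\pi^2}-\frac{2n}{\pi}\cot\frac{\pi}{2n}\quad(n\ge1).
\end{equation}

\begin{thm}\label{thm:main}
The series $\mathfrak d:=\sum_{n\ge1}w_n\sigma_n$ has a finite positive sum. For some constant $C>0$ and every integer $N\ge2$,
\begin{equation}\label{eq:main}
\Big|\frac1{\sqrt N}\log\frac{d_N}{\sqrt{N!}}+\mathfrak d\Big|\le \frac{C\log N}{N^{1/8}}.
\end{equation}
\end{thm}

Since $N^{-1/8}\log^2N$ is bounded, this contains the theorem of \cite{AE}. It does not reach the error of order about $N^{-1/2}$ suggested there. Numerically, $\mathfrak d\approx0.7003$. As a check that plays no part in the proof, one can use the exact maxima tabulated in \cite[Section 3]{VP} for $N=10,20,\dots,130$. For each of them, $\log(\sqrt{N!}/d_N)$ plus the Stirling correction $\frac14\log(2\pi N)$ is within $1/2$ of $\mathfrak d\sqrt N$.

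Maximizing $\dim\lambda$ amounts to finding a ground state of a log gas on $\Z$, and our guiding idea comes from the theory of lattice gases. Hubbard \cite{Hu} and Pokrovsky--Uimin \cite{PU} found that, under a convex repulsion at fixed density, it is optimal to space the particles as evenly as the lattice allows. Convexity is also behind the crystallization theorem of Sandier--Serfaty \cite{SS} for the continuum log gas. We do not invoke these results. We use the idea through the inequality $m(m-1)\ge0$ for $m\in\Z$, in the manner of Yamada's lower bound \cite{Ya} on the variance of a particle count.

Two further ingredients have known origins. Lemma~\ref{lem:hook} is a form of an identity used by Nekrasov--Okounkov \cite{NO}; see also \cite[Section 3.3]{TN}. Proposition~\ref{prop:exp} is a lattice counterpart of the expansion around the limit shape due to Logan--Shepp \cite{LS} and Vershik--Kerov \cite{VK}. Both are proved below, and no result of \cite{AE} is used. Section~\ref{sec:outline} describes how the pieces fit together.

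\section{Preliminaries}

\subsection{Partitions and the hook length formula}

We identify $\lambda=(\lambda_1\ge\lambda_2\ge\cdots)\in\mathbb Y_N$ with its set of cells $\{(i,j):1\le j\le\lambda_i\}$, and write $\lambda_j'$ for the length of column $j$. The cell $(i,j)$ has hook length $h_{i,j}=\lambda_i-j+\lambda_j'-i+1$. By the formula of Frame--Robinson--Thrall \cite{FRT},
\begin{equation}\label{eq:hl}
\dim\lambda=N!\prod_{(i,j)\in\lambda}h_{i,j}^{-1}.
\end{equation}

\subsection{Step functions}

Write $t_+=\max(t,0)$ and $\{t\}=t-\lfloor t\rfloor$. For a function $g$ on $\Z$, put
\[
\nabla_ng(x):=g(x+n)-g(x),\qquad \Delta g(x):=g(x+1)-2g(x)+g(x-1).
\]
Sums over $x$ or $y$, and the norms $\|\cdot\|_p$, are always taken over $\Z$.

We encode $\lambda$ by the function
\[
f(x):=x_++\#\{(i,j)\in\lambda: j-i=x\},\qquad x\in\Z,
\]
so that $2f(x)-x$ traces the boundary of the rotated Young diagram. This standard encoding is a bijection from $\mathbb Y_N$ onto the set $\mathcal S_N$ of functions $f:\Z\to\Z$ such that
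\[
\nabla_1f\in\{0,1\},\qquad f(x)=x_+\text{ for large }|x|,\qquad \sum_x\big(f(x)-x_+\big)=N.
\]
Its inverse is denoted by $f\mapsto\lambda(f)$. The step $\nabla_1f$ equals $1$ at the points $j-1-\lambda'_j$, $j\ge1$, and $0$ at the points $\lambda_i-i$, $i\ge1$. Thus the cells of $\lambda$ correspond to the pairs $x<y$ with $\nabla_1f(x)=1$ and $\nabla_1f(y)=0$, and the hook length of such a cell is $y-x$.

Define $\phi:\Z\to\R$ by $\phi(x):=\log|x|$ for $x\neq0$ and $\phi(0):=-\log(2\pi)$. The value at $0$ is chosen to cancel the constant in Stirling's formula later on. Let $\Phi$ be the even function on $\Z$ with $\Phi(0)=0$ and $\Delta\Phi=\phi$. For finitely supported $a,b:\Z\to\R$, set
\[
B(a,b):=\sum_{x,y}a(x)b(y)\Phi(x-y).
\]

\begin{lem}\label{lem:hook}
For $f\in\mathcal S_N$, the hook lengths of $\lambda(f)$ satisfy $\sum_{(i,j)}\log h_{i,j}=\frac12B(\Delta f,\Delta f)$.
\end{lem}

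\begin{proof}
Let $\eta:=\nabla_1f$ and $\Phi_+(x):=\Phi(x_+)$. Then $\Delta f$ is the backward difference both of $\eta$, which vanishes near $-\infty$, and of $\eta-1$, which vanishes near $+\infty$. Since $\Phi_+(y-x)=0$ for $x\ge y$, we can sum by parts in $x$ and then in $y$ without boundary terms:
\[
\frac12B(\Delta f,\Delta f)=\sum_{x,y}\Delta f(x)\Delta f(y)\Phi_+(y-x)
=\sum_{x,y}\eta(x)\big(1-\eta(y)\big)\Delta\Phi_+(y-x).
\]
The factor $\Delta\Phi_+(y-x)$ equals $0$ for $y<x$ and $\log(y-x)$ for $y>x$. The terms with $y=x$ vanish because $\eta(1-\eta)=0$. What remains is the sum of $\log h_{i,j}$ over the cells.
\end{proof}

\subsection{The limit shape $\omega$}

Let $X:=2\sqrt N\cos\alpha$, where $\alpha$ is uniform on $[0,\pi]$, and define
\[
\omega(t):=\E(t-X)_+,\qquad t\in\R .
\]
Then $2\omega(t)-t$ is the limit shape of \cite{LS,VK}, scaled for partitions of size $N$. The function $\omega$ is convex and satisfies $\omega(t)\ge t_+$, with equality for $|t|\ge2\sqrt N$. Its derivative is the distribution function of $X$, so
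\begin{equation}\label{eq:slope}
\omega'\big(-2\sqrt N\cos\pi\rho\big)=\rho,\qquad 0\le\rho\le1 .
\end{equation}

Let $Y:=\lfloor X+U\rfloor$, where $U$ is uniform on $[0,1)$ and independent of $X$. Given $X$, the variable $Y$ has mean $X$ and variance at most $1/4$. It equals $x\in\Z$ with conditional probability $(1-|x-X|)_+$, which is the second difference of $x\mapsto(x-X)_+$. Hence
\begin{equation}\label{eq:law}
\Delta\omega(x)=\mathbb P(Y=x).
\end{equation}
Summing by parts against $x^2/2$ and using $\E X^2=2N$, we find
\begin{equation}\label{eq:area}
\sum_x\big(\omega(x)-x_+\big)=\tfrac12\E Y^2\in\big[N,N+\tfrac18\big].
\end{equation}

We also need two integrals. Adding the Fourier series $\log|2\sin(\theta/2)|=-\sum_{k\ge1}k^{-1}\cos k\theta$ at $\theta=\alpha+\beta$ and $\theta=\alpha-\beta$ gives the classical expansion
\begin{equation}\label{eq:cheb}
\log|2\cos\alpha-2\cos\beta|=-\sum_{k\ge1}\frac2k\cos k\alpha\cos k\beta ,
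\end{equation}
which converges in $L^2(d\alpha)$, uniformly in $\beta$. Averaging over $\alpha$ shows that
\[
V(t):=\E\log|t-X|-\tfrac12\log N
\]
vanishes for $|t|\le2\sqrt N$. Outside this interval $V$ increases with $|t|$, so $V\ge0$ everywhere.

Next, let $X'=2\sqrt N\cos\beta$ be an independent copy of $X$, and put $Z:=2\cos\alpha-2\cos\beta$. Then $\E Z^2=4$. Also $\E [Z^2\log|Z|]=4$, since only the term $-8\cos\alpha\cos\beta$ of $Z^2$ contributes when integrated against \eqref{eq:cheb}. As $X-X'=\sqrt N Z$, it follows that
\begin{equation}\label{eq:K}
\E K(X-X')=N\log N-N,\qquad\text{where}\quad K(t):=\tfrac12t^2\log|t|-\tfrac34t^2 .
\end{equation}
Here $K(0)=0$. Note that $K'(t)=t\log|t|-t$ and $K''(t)=\log|t|$.

\subsection{Expansion around $\omega$}

For a finitely supported $u:\Z\to\R$, define
\[
\Theta(u):=\frac12\sum_{n\ge1}w_n\|\nabla_nu\|_2^2 .
\]
The weights \eqref{eq:ws} satisfy $n^{-2}\le w_n\le2n^{-2}$, and $\sum_{n\ge1} w_n=\log(2\pi)$ by telescoping.

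\begin{prop}\label{prop:exp}
Let $N\ge2$ and $f\in\mathcal S_N$, and let $u:=f-\omega$ on $\Z$. Then
\begin{equation}\label{eq:exp}
\log\frac{\sqrt{N!}}{\dim\lambda(f)}=\Theta(u)+\sum_xV(x)u(x)+O\big(\|u\|_\infty+\log N\big).
\end{equation}
Moreover, $V(x)u(x)\ge0$ for all $x$.
\end{prop}

\begin{proof}
If $V(x)\ne0$, then $|x|>2\sqrt N$ and $u(x)=f(x)-x_+\ge0$. This proves the last claim. By \eqref{eq:hl} and Lemma~\ref{lem:hook}, the left side of \eqref{eq:exp} equals
\[
\tfrac12B(\Delta u,\Delta u)+B(\Delta u,\Delta\omega)+\tfrac12\big(B(\Delta\omega,\Delta\omega)-\log N!\big).
\]
We evaluate these three terms in turn. Since $u$ is finitely supported, we may sum by parts freely.

\smallskip
{\bf Step 1: The quadratic term.}
We have $\Delta\phi(\pm n)=-w_n$ for $n\ge1$, and $\Delta\phi(0)=2\sum_{n\ge1}w_n$. Therefore
\[
B(\Delta u,\Delta u)=\sum_{x,y}u(x)u(y)\Delta\phi(x-y)
=\sum_{n\ge1}w_n\sum_x\big(2u(x)^2-2u(x)u(x+n)\big)=2\Theta(u).
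\]

{\bf Step 2: The linear term.}
Extend $\phi$ to $\R$ by linear interpolation. By \eqref{eq:law}, and by conditioning on $X$,
\[
B(\Delta u,\Delta\omega)=\sum_xu(x)\,\E\phi(x-Y)=\sum_xu(x)\,\E\phi(x-X).
\]
The interpolation error $\big|\phi(t)-\log|t|\big|$ is at most $Ct^{-2}$ for $|t|\ge1$, and at most $C-\log|t|$ for $|t|<1$. Writing $L(t):=-\log\operatorname{dist}(t,\Z)$, we get
\[
\sum_x\E\big|\phi(x-X)-\log|x-X|\big|\le C+2\E L(X)=C+\frac2\pi\int_{-1}^1\frac{L(2\sqrt Ns)}{\sqrt{1-s^2}}\,ds .
\]
The last integral is bounded uniformly in $N$ by H\"older's inequality with exponents $3$ and $3/2$, because $L^3$ is periodic and locally integrable. Consequently,
\[
B(\Delta u,\Delta\omega)=\sum_xu(x)\big(V(x)+\tfrac12\log N\big)+O(\|u\|_\infty).
\]
By \eqref{eq:area} we have $|\sum_xu(x)|\le1/8$, so the constant $\frac12\log N$ contributes $O(\log N)$.

\smallskip
{\bf Step 3: The constant term.}
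For integers $x\ge1$, the definition of $\Phi$, Stirling's formula and a Taylor expansion of $K$ give
\begin{align*}
\Phi(x+1)-\Phi(x)=\log \frac{x!}{\sqrt{2\pi}}&=\big(x+\tfrac12\big)\log x-x+O(1/x)\\
&=K(x+1)-K(x)+O(1/x).
\end{align*}
Both $\Phi$ and $K$ are even, so $\Phi(x)=K(x)+O(\log(2+|x|))$ on $\Z$. Let $(X',Y')$ be an independent copy of $(X,Y)$. By \eqref{eq:law},
\[
B(\Delta\omega,\Delta\omega)=\E\Phi(Y-Y')=\E K(Y-Y')+O(\log N).
\]
Now $Y-Y'=X-X'+\delta$, where $|\delta|\le2$ and $\E[\delta\mid X,X']=0$. For $|t|\le4\sqrt N$ we have
\[
|K(t+\delta)-K(t)-\delta K'(t)|\le2\int_{t-2}^{t+2}\big|\log|s|\big|\,ds\le C\log N .
\]
Take $t=X-X'$ and use \eqref{eq:K}. This gives
\[
B(\Delta\omega,\Delta\omega)=N\log N-N+O(\log N)=\log N!+O(\log N),
\]
which completes the proof.
\end{proof}

\subsection{Proof outline}\label{sec:outline}

The proof in \cite{AE} starts from the continuous expansion of \cite{VK}. That expansion contains a Sobolev norm, which favors diagrams close to the limit shape, and a sum over hooks, which favors diagrams with few short hooks. The two terms pull in different directions. In Proposition~\ref{prop:exp}, a single form $\Theta$ takes the place of both, and all of its weights $w_n$ are positive.

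We may therefore bound $\|\nabla_nu\|_2^2$ from below separately for each $n$. In Section~\ref{sec:local} we do this using only the fact that $\nabla_nf$ is an integer. The bound is attained, up to a small error, whenever $\nabla_nf$ is everywhere one of the two integers adjacent to $\nabla_n\omega$. In Section~\ref{sec:global} we sum over $n$, and observe that one rounding of $\omega$ has this property for all $n$ at once.

\subsection{Policy on constants}

The letters $C$ and $c$ stand for positive absolute constants, which need not be the same at each occurrence. The constants implied by $O(\cdot)$ are absolute as well. In particular, none of them depends on $N$, $n$ or $f$. We always assume that $N\ge2$.

\section{Local optimizers}\label{sec:local}

The following estimate describes the contribution to $\Theta$ of the increments of a fixed length $n$.

\begin{thm}\label{thm:local}
Let $n\ge1$ and $f\in\mathcal S_N$. Put $u:=f-\omega$ and $m_n:=\nabla_nf-\lfloor\nabla_n\omega\rfloor$. Then $0<\sigma_n\le1/2$, and
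\begin{equation}\label{eq:local}
\|\nabla_nu\|_2^2=2\sigma_n\sqrt N+\sum_xm_n(x)\big(m_n(x)-1\big)+O\big(n^2(1+\|u\|_\infty)\big).
\end{equation}
\end{thm}

Since $m_n$ is integer valued, the sum in \eqref{eq:local} is nonnegative. It vanishes when $m_n$ takes only the values $0$ and $1$.

\begin{proof}
Let $r:=\{\nabla_n\omega\}$, so that $\nabla_nu=m_n-r$. Expanding both sides verifies the identity
\begin{equation}\label{eq:key}
(\nabla_nu)^2=m_n(m_n-1)+r(1-r)+(1-2r)\nabla_nu ,
\end{equation}
in which every term is finitely supported. To sum the last two terms over $x$, note that a nondecreasing function $g$ on $\Z$ with limits $0$ and $n$ has $\|\nabla_ng\|_1=n^2$, by telescoping. As $\omega$ is convex, this applies to each of $\nabla_n\omega$, $\lfloor\nabla_n\omega\rfloor$ and $n\omega'$.

The function $r$ is the difference of the first two of these, so $\|\nabla_nr\|_1\le2n^2$. Using $\sum_x\nabla_nu(x)=0$ and summing by parts, we obtain
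\[
\Big|\sum_x\big(1-2r(x)\big)\nabla_nu(x)\Big|=2\Big|\sum_xu(x+n)\nabla_nr(x)\Big|\le4n^2\|u\|_\infty .
\]

Next, $r(1-r)=\psi(\nabla_n\omega)$ for the $1$-Lipschitz function $\psi(t):=\{t\}(1-\{t\})$. If $t\in[x,x+1]$, then both $\nabla_n\omega(x)$ and $n\omega'(t)$ lie in $[n\omega'(x),n\omega'(x+n)]$. The lengths of these intervals, over $x\in\Z$, add up to $n^2$. Hence, with the substitution \eqref{eq:slope},
\[
\sum_xr(x)\big(1-r(x)\big)=\int_\R\psi\big(n\omega'(t)\big)\,dt+O(n^2)
=2\pi\sqrt N\int_0^1\psi(n\rho)\sin(\pi\rho)\,d\rho+O(n^2).
\]
On each interval $[\frac jn,\frac{j+1}n]$, the function $\rho\mapsto\psi(n\rho)$ has second derivative $-2n^2$. It vanishes at the endpoints, where its slopes are $n$ and $-n$. Two integrations by parts therefore give
\[
\pi\int_0^1\psi(n\rho)\sin(\pi\rho)\,d\rho=\frac{4n^2}{\pi^2}-\frac{2n}\pi\sum_{j=1}^{n-1}\sin\frac{\pi j}n=\sigma_n .
\]
This proves \eqref{eq:local}. It also shows that $0<\sigma_n\le1/2$, because $0<\psi\le1/4$ off $\Z$.
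\end{proof}

\subsection{Fluctuations}

The errors in \eqref{eq:exp} and \eqref{eq:local} involve $\|u\|_\infty$. We control it by a standard splitting of frequencies, as in the inequality of Brezis--Gallouet \cite{BG}.

\begin{lem}\label{lem:sup}
If $f\in\mathcal S_N$ and $u=f-\omega$, then $\|u\|_\infty\le C+C\sqrt{\Theta(u)\log N}$.
\end{lem}

\begin{proof}
Let $\hat u(\xi):=\sum_xu(x)e^{ix\xi}$. For $1\le n\le\pi/|\xi|$ we have $w_n(1-\cos n\xi)\ge c\xi^2$. So, by Parseval's identity,
\[
\Theta(u)=\frac1{2\pi}\int_{-\pi}^\pi|\hat u(\xi)|^2\sum_{n\ge1}w_n(1-\cos n\xi)\,d\xi\ge c\int_{-\pi}^\pi|\xi|\,|\hat u(\xi)|^2\,d\xi .
\]
Both $f(x)-x_+$ and $\omega(x)-x_+$ are nonnegative, so \eqref{eq:area} gives $|\hat u|\le\|u\|_1\le2N+1$. We use this bound for $|\xi|\le1/N$ and the Cauchy--Schwarz inequality elsewhere:
\[
\|u\|_\infty\le\frac1{2\pi}\int_{-\pi}^\pi|\hat u(\xi)|\,d\xi\le C+C\Big(\int_{1/N}^\pi\frac{d\xi}\xi\Big)^{1/2}\,\Theta(u)^{1/2}. \qedhere
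\]
\end{proof}

\section{Global optimizers}\label{sec:global}

It remains to sum Theorem~\ref{thm:local} over $n$. Since $0<w_n\sigma_n\le n^{-2}$, we have
\begin{equation}\label{eq:tail}
0<\mathfrak d<\infty\qquad\text{and}\qquad \sum_{n>R}w_n\sigma_n\le \frac1R\quad\text{for every integer }R\ge1 .
\end{equation}

\subsection{Lower bound}

\begin{prop}\label{prop:lower}
Every $f\in\mathcal S_N$ satisfies
\[
\log\frac{\sqrt{N!}}{\dim\lambda(f)}\ge\mathfrak d\sqrt N-CN^{3/8}\log N .
\]
\end{prop}

\begin{proof}
Let $u:=f-\omega$, $M:=1+\|u\|_\infty$ and $R:=\lceil N^{1/8}\rceil$. Discard the terms of $\Theta(u)$ with $n>R$, and apply Theorem~\ref{thm:local} to the others. By \eqref{eq:tail} and $n^2w_n\le2$, this gives the first of the bounds
\[
\Theta(u)\ge\mathfrak d\sqrt N-\frac{\sqrt N}R-CRM,\qquad\qquad \Theta(u)\ge\frac{cM^2}{\log N}-C .
\]
The second follows from Lemma~\ref{lem:sup}. Average the two with weights $1-1/R$ and $1/R$, and insert the result in Proposition~\ref{prop:exp}. Since $Vu\ge0$, we obtain
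\[
\log\frac{\sqrt{N!}}{\dim\lambda(f)}\ge\mathfrak d\sqrt N-\frac{C\sqrt N}R-C\log N+\Big(\frac{cM^2}{R\log N}-CRM\Big).
\]
The quadratic in parentheses is at least $-CR^3\log N$, whatever the value of $M$. Both $R^3$ and $\sqrt N/R$ are $O(N^{3/8})$, and the claim follows.
\end{proof}

\subsection{Upper bound}

\begin{prop}\label{prop:upper}
Some $f\in\mathcal S_N$ satisfies
\[
\log\frac{\sqrt{N!}}{\dim\lambda(f)}\le\mathfrak d\sqrt N+CN^{1/4}.
\]
\end{prop}

\begin{proof}
We round $\omega$ by the largest remainder rule of apportionment. List the finitely many integers $x$ with $\omega(x)\notin\Z$ in decreasing order of $\{\omega(x)\}$, putting the larger $x$ first in case of a tie. By \eqref{eq:area}, the integer
\[
k:=N-\sum_x\big(\lfloor\omega(x)\rfloor-x_+\big)
\]
satisfies $-\frac18\le k\le\sum_x\{\omega(x)\}$. So $k$ is nonnegative and at most the length of the list. Call the first $k$ points of the list \emph{raised}. Set $f:=\lfloor\omega\rfloor+1$ at the raised points and $f:=\lfloor\omega\rfloor$ at all other integers. Then $\sum_x(f(x)-x_+)=N$. The function $u:=f-\omega$ vanishes for $|x|\ge2\sqrt N$ and has $\|u\|_\infty<1$.

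We claim that
\begin{equation}\label{eq:round}
-1<u(y)-u(x)\le1\qquad\text{for all integers }x<y .
\end{equation}
Indeed, let $D:=\{\omega(x)\}-\{\omega(y)\}\in(-1,1)$. If both points are raised or neither is, then $u(y)-u(x)=D$. If only $y$ is raised, the difference is $D+1$, and $D\le0$. If only $x$ is raised, the difference is $D-1$, and $D>0$ by the rule for ties. This proves \eqref{eq:round}.

By \eqref{eq:round}, the integer $m_n(x)=\nabla_nu(x)+\{\nabla_n\omega(x)\}$ lies in $(-1,2)$. Hence
\begin{equation}\label{eq:01}
m_n(x)\in\{0,1\}\qquad\text{for all }n\ge1\text{ and }x\in\Z .
\end{equation}
For $x<2\sqrt N$ we have $0\le\nabla_1\omega(x)<1$, so $\nabla_1f(x)=m_1(x)\in\{0,1\}$. For $x\ge2\sqrt N$ we have $\nabla_1f(x)=1$. Thus $f\in\mathcal S_N$.

Let $R:=\lceil N^{1/4}\rceil$. For $n\le R$ we apply Theorem~\ref{thm:local} together with \eqref{eq:01}. For $n>R$ we use $\|\nabla_nu\|_2^2\le4\|u\|_2^2\le C\sqrt N$. This yields
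\[
\Theta(u)\le\sum_{n\le R}w_n\big(\sigma_n\sqrt N+Cn^2\big)+C\sqrt N\sum_{n>R}w_n\le\mathfrak d\sqrt N+CN^{1/4}.
\]
Finally, $Vu$ vanishes identically, so the claim follows from Proposition~\ref{prop:exp}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

By \eqref{eq:tail}, the constant $\mathfrak d$ is positive and finite. Since $d_N$ is the maximum of $\dim\lambda(f)$ over $f\in\mathcal S_N$, Propositions~\ref{prop:lower} and~\ref{prop:upper} show that
\[
-CN^{1/4}\le\log\frac{d_N}{\sqrt{N!}}+\mathfrak d\sqrt N\le CN^{3/8}\log N
\]
for all $N\ge2$. Dividing by $\sqrt N$ gives \eqref{eq:main}. \qed

\end{document}
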